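# The Critical Behavior of All Solutions of the Schlesinger Equations, and Dubrovin's Conjecture on Algebraic Frobenius Manifolds

Claude

*Autonomous unpublished manuscript*

AMS CLASSIFICATION: 34M56, 34M55, 53D45

## 1 Introduction

This paper is about the Schlesinger equations

$$dA_i=\sum_{j\ne i}[A_j,A_i]\,d\ln(a_i-a_j),\qquad i=1,\dots,n.\tag{S}$$

Here the $A_i$ are $r\times r$ matrices, and $a=(a_1,\dots,a_n)$ ranges over the space $Z$ of $n$ distinct complex numbers. The equations make the monodromy of

$$\frac{dY}{dz}=\sum_i\frac{A_i}{z-a_i}\,Y\tag{1}$$

independent of $a$. The matrix $A_\infty=-\sum A_i$ is constant. For $r=2$ and $a=(0,x,1)$, they reduce to the sixth Painlevé equation

$$y_{xx}=\frac12\Big[\frac1y+\frac1{y-1}+\frac1{y-x}\Big]y_x^2-\Big[\frac1x+\frac1{x-1}+\frac1{y-x}\Big]y_x+\frac{y(y-1)(y-x)}{x^2(x-1)^2}\Big[\alpha+\frac{\beta x}{y^2}+\frac{\gamma(x-1)}{(y-1)^2}+\frac{\delta x(x-1)}{(y-x)^2}\Big].\tag{PVI}$$

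We describe every solution of (S) near every collision of the poles, with no condition on the rank, the eigenvalues or the monodromy. We deduce the complete list of critical behaviors of PVI. We also prove Dubrovin's conjecture on algebraic Frobenius manifolds.

Every solution of (S) is meromorphic on the universal covering $\widetilde Z$ [Ma]. We call its polar set $\Theta$. Branching therefore comes from the collisions, which are the *critical points*. One wants to know the behavior of a solution at a critical point, and how its behaviors at different critical points are related.

Sato, Miwa and Jimbo [SMJ] constructed solutions with a prescribed limit at a collision, and Jimbo [J] solved both problems for generic solutions of PVI. Guzzetti [G1] used the elliptic representation to expand the transcendents in convergent series of $x^{\nu}$ and $x^{1-\nu}$ on spiral domains. His domains are separated by gaps, which may contain poles, and some monodromy data are excluded. He later tabulated the known behaviors [G2] and discussed whether the table is complete [G3].

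In higher rank, expansions are known for generic monodromy [GL, TX]. Bolibruch [B] studied the regularity of the limit of (1) at a collision, and Vyugin [V] obtained convergent expansions for $2\times2$ systems. To our knowledge, no description of all solutions in higher rank was available. This matters in applications, because the monodromy of quantum cohomology is resonant.

### 1.1 Our results

#### 1.1.1 Local Representation

A collision is described by a rooted tree with leaves $1,\dots,n$. We call the other vertices *components*, and write $p(v)$ for the parent of $v$. Every vertex $v$ except the root has a position $b_v\in\mathbb C$, and siblings have different positions. Every component $v$ except the root has a small scale $x_v\neq0$. Define coordinates on the components by

$$z_{\rm root}=z,\qquad z_{p(v)}=b_v+x_vz_v,$$

and let $a_i$ be the point $z_{p(i)}=b_i$. Up to an affine change of $z$, this describes all simultaneous and nested collisions. A *simple collision* is

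$$a_i=xb_i\quad(i\le k),\qquad a_j=b_j\quad(j>k).\tag{2}$$

Put $\ell_v=\ln x_v$. Fix a branch of the solution for $b$ near a point $b^0$ and $\Re\ell_v\ll0$. Let $M_v$ be the monodromy of (1) around the cluster of poles descending from $v$. Choose any

$$L_v=\Lambda_v-\tau_v,\qquad e^{2\pi i\Lambda_v}=M_v,\qquad \tau_v\in\mathbb R,$$

and define the domain

$$\mathcal D(\epsilon;L)=\big\{(b,\ell):\ |b-b^0|<\epsilon,\ \ \|x_v^{L_v}\|<\epsilon,\ \ \|x_v^{1-L_v}\|<\epsilon\ \text{ for all }v\big\}.$$

**Theorem 1.** *For every solution of (S), every collision and every choice of the $L_v$, there are $\epsilon>0$, matrix functions $P_i(b,g,h)$ and a scalar function $Q(b,g,h)$ with the following properties. They are holomorphic for $|b-b^0|<\epsilon$ and for $r\times r$ matrices $g_v,h_v$ of norm less than $\epsilon$. In $\mathcal D(\epsilon;L)$,*

$$A_i=\frac{P_i\big(b,\;x^{L},\;x^{1-L}\big)}{Q\big(b,\;x^{L},\;x^{1-L}\big)},$$

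*and the denominator vanishes exactly on $\Theta$.*

*Observation 1.* These domains leave no gaps. Given $\omega$ with $\Re\omega<0$, we can choose $L_v$ so that all its eigenvalues satisfy $0<\Re(\sigma\omega)/\Re\omega<1$. Then $x_v^{L_v}$ and $x_v^{1-L_v}$ tend to $0$ as $\ell_v\to\infty$ in a sector around the direction $\omega$. Hence, for any $C$, finitely many domains cover all sufficiently large $\ell_v$ with $|\Im\ell_v|\le -C\,\Re\ell_v$. This includes all rays and logarithmic spirals in $x_v$, and the poles near them.

#### 1.1.2 Critical Behavior

Consider a simple collision (2) with $b$ fixed, along a curve not contained in $\Theta$. Let $x\to0$ with $\arg x$ bounded. Choose $\tau\in[0,1)$ and $L$ with eigenvalues $\sigma_1,\dots,\sigma_r$ in the strip $0<\Re\sigma<1$.

A *regular series* is a convergent power series in finitely many functions $x^\lambda\ell^j$, with $\Re\lambda>0$ and $j\ge0$ an integer. Collecting terms, we write it as

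$$P=\sum_\lambda p_\lambda(\ell)\,x^\lambda,\qquad p_\lambda\ \text{polynomials}.$$

Its *order* $\kappa$ is the least $\Re\lambda$ that occurs. Its *leading part* $P^\flat$ is the finite sum of the terms with $\Re\lambda=\kappa$. Thus $P=P^\flat+O(|x|^{\kappa+\epsilon})$ for some $\epsilon>0$.

By Theorem 1, the entries of the $A_i$ are quotients of regular series. For special monodromy data their first coefficients vanish. The next theorem bounds the depth of this cancellation uniformly.

**Theorem 2.** *Given $r,n,m$ and $T>0$, there is an integer $N$ with the following property. Take any solution of (S) for which the eigenvalues of $A_1,\dots,A_n,A_\infty$ have real parts in $[-T,T]$. Take any simple collision as above, and any polynomial $f$ of degree at most $m$ in the entries of the $A_i$. Then either $f(A)\equiv0$ along the curve, or $f(A)=P/Q^m$, where $P,Q$ are regular series whose leading parts are linear combinations of*

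$$x^{k_0+k_1\sigma_1+\dots+k_r\sigma_r}\,(\ln x)^j,\qquad k_i\in\mathbb Z,\quad |k_i|\le N,\quad 0\le j\le N.$$

So in every rank there is a *finite* table of critical behaviors, valid for all monodromy data with bounded local exponents. Our proof does not give the value of $N$.

*Observation 2.* If the eigenvalues of $M$ have modulus one, then $Q^\flat=x^\kappa q(\ell)$ with $q$ a polynomial. In this case poles do not accumulate at $x=0$ in any sector.

#### 1.1.3 The Painlevé 6 Equation

The substitutions $y\mapsto x/y$ and $y\mapsto(y-x)/(y-1)$ generate a group of order four. It maps solutions of PVI to solutions of PVI, permuting the parameters $\alpha,-\beta,\gamma,\frac12-\delta$. In the elliptic representation it acts by adding half-periods.

**Theorem 3.** *For all $\alpha,\beta,\gamma,\delta$, every branch of every solution of PVI is a quotient $P/Q$ of regular series at $x=0$. After one of the four substitutions, its leading term $y_0=P^\flat/Q^\flat$ is one of the following.*

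1. *$y_0=cx^\lambda$, with $c\neq0$ and $0<\Re\lambda\le\frac12$.*
2. *$1/y_0=c_+x^{\lambda}+c_0+c_-x^{-\lambda}$, with $\lambda\in i\mathbb R\setminus\{0\}$ and*
$$c_0=\frac{\lambda^2+2\alpha-2\gamma}{2\lambda^2},\qquad 4c_+c_-=c_0^2-\frac{2\alpha}{\lambda^2}.$$
3. *$1/y_0=\frac12(\gamma-\alpha)\ln^2x+c_1\ln x+c_0$, with $c_1^2=2(\gamma-\alpha)c_0+2\alpha$.*
4. *$y_0$ is a constant other than $0,1$, with $\alpha(y_0-1)^2=\gamma$.*
5. *$\alpha=0$ and $y_0=cx^{-\theta}$, with $c\ne0$, $\theta^2=2\gamma$ and $\Re\theta>0$.*

These types of behavior are known [G2, G3]. The theorem shows that there are no others. The points $x=1,\infty$ follow by the usual symmetries.

#### 1.1.4 Connection Problem

In Section 2 we attach to each component a linear system, its *limit system*. Its monodromy is the restriction of the monodromy of (1). The limit systems and their gluing are the integration constants at the collision, and $P_i,Q$ are computed from them by an explicit iteration. To relate two collisions, one restricts the same monodromy data in two ways.

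So for all solutions, the connection problem reduces to the monodromy problem of the limit systems. For PVI these have rank two and three singular points. In general we do not claim formulae in closed form. The classical case [SMJ, J] is the one in which the limit systems live on trivial bundles.

#### 1.1.5 Algebraic Solutions and Frobenius Manifolds

**Theorem 4.** *A solution of (S) with finitely many branches around a simple collision is given there by convergent Puiseux series. A solution with finitely many branches on $Z$ is algebraic.*

The first statement was proved for PVI by Iwasaki [I]. The second is close to a theorem of Cousin [C].

Every semisimple Frobenius manifold gives a solution of (S), so Theorems 1 and 2 describe it wherever canonical coordinates collide. Let its Euler field be $\sum d_\alpha t^\alpha\partial_\alpha$, with unit $\partial_1$ and $d_1=1$. It is *algebraic* if its potential is an algebraic function of $t$, and *irreducible* if it is not a product.

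Dubrovin conjectured that the irreducible semisimple algebraic Frobenius manifolds with positive degrees correspond to the primitive, or quasi-Coxeter, conjugacy classes of finite Coxeter groups [D1, D2]. An element $w$ of a finite real reflection group $W$ of rank $n$ is *quasi-Coxeter* if $w=s_1\cdots s_n$ for reflections $s_i$ that generate $W$.

We take positive degrees to mean $0<d_\alpha\le1$, as in the polynomial case. We identify manifolds that differ by an isomorphism, by analytic continuation, by a rescaling of the metric, or by a Legendre transformation that replaces the unit by a flat field of the same degree. The last operation gives nothing new when only one $d_\alpha$ equals $1$.

**Theorem 5.** *Irreducible semisimple algebraic Frobenius manifolds of dimension $n$ with $0<d_\alpha\le1$ are in one to one correspondence with isomorphism classes of pairs $(W,w)$. Here $W$ is an irreducible finite real reflection group of rank $n$, and $w\in W$ is quasi-Coxeter. If the eigenvalues of $w$ are $-e^{2\pi i\mu_\alpha}$, with $-\frac12<\mu_1\le\dots\le\mu_n<\frac12$, then $d_\alpha=1+\mu_1-\mu_\alpha$.*

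The polynomial case is Hertling's theorem [H], and dimension three follows from [DM]. Finite braid orbits of Stokes matrices were studied by Stefanov [St] and Michel [Mi]. Algebraic manifolds for certain regular classes were constructed by Dinar [Di]. We know of no earlier proof of the full correspondence.

We use several ideas from the literature. Cutting the sphere along circles and matching Laurent series is the method of [GL]. Pairs of matrices with $gh=hg=x$ are the local model for sheaves on a degenerating curve [F]. The proof of Theorem 2 uses an ideal of successive derivatives, as in the theory of Bautin ideals. Lemma 4 adapts an argument of [Mi] to forms that are not assumed definite.

## 2 The Limit Systems

We use Malgrange's theorem [Ma] in the following form, which needs no non-resonance condition.

*Let a holomorphic bundle on $\mathbb P^1$ carry a connection with logarithmic poles at $\infty$ and at finitely many other points. Let these other points move holomorphically, remaining distinct, over a contractible base. Then there is a unique extension to a bundle with an integrable logarithmic connection on the total space. Near a moving point $b$ it is the pull-back of the initial germ by $z-b$, and near $\infty$ by $1/z$.*

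In particular, a basis of the fiber at $\infty$ is carried along the base.

Applied to (1), the theorem gives bundles $E(a)$ of degree zero for $a\in\widetilde Z$. Where $E(a)$ is trivial, take the global frame that equals the given basis at $\infty$. In this frame the connection is (1), and its residue matrices are the solution $A_i(a)$. Conversely, where the solution is holomorphic, uniqueness shows that $E(a)$ is trivial. Thus $\Theta$ is the set where $E(a)$ is not trivial.

Attach a sphere $C_v$ with coordinate $z_v$ to each component. A component $v$ other than the root meets its parent at a *node*. The local coordinates on the two sides are

$$\zeta=z_{p(v)}-b_v,\qquad \zeta'=1/z_v,\qquad \zeta\zeta'=x_v.$$

Fix $\rho>0$ so that the discs of radius $2\rho$ about the nodes are disjoint and contain no other pole. The *core* of $C_v$ is the complement of the discs of radius $\rho$. For $|x_v|<\rho^2$, the $z$-sphere is the union of the cores and the *necks* $|x_v|/\rho\le|\zeta|\le\rho$.

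Fix one value $(b^0,\ell^0)$. On each neck, $E$ has a frame in which the horizontal sections have coordinates $\zeta^{\Lambda}\xi$, with $\xi\in\mathbb C^r$. It has a second frame in which the same sections have coordinates $\zeta'^{\,-\Lambda}\xi$. We call these the *normal frames*.

Use the first frame to extend $E$ from the core of the parent across $|\zeta|<\rho$. Use the second to extend it from the core of $v$ across $|\zeta'|<\rho$. We obtain bundles $E_v$ on $C_v$ with logarithmic connections. These are the limit systems. Malgrange's theorem extends them, with their normal frames, to all $b$ near $b^0$. The residues on the two sides of a node are opposite, so the residue theorem gives

$$\sum_v\deg E_v=0.\tag{3}$$

**Lemma 1.** *For all $(b,\ell)$, the bundle $E(a)$ is obtained from the $E_v(b)$ by identifying the normal coordinates $c,c'$ on each neck by*

$$c(\zeta)=x^{\Lambda}c'(\zeta').\tag{4}$$

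*Its basis at $\infty$ is that of $E_{\rm root}(b)$.*

*Proof.* The gauge transformation (4) carries $d+\Lambda\,d\ln\zeta'$ to $d-\Lambda\,d\ln\zeta$, including the components along $d\ell$. So the glued bundles carry an integrable logarithmic connection over the contractible space of $(b,\ell)$. It agrees with $E$ at $(b^0,\ell^0)$, and uniqueness applies. $\Box$

The bundles $E_v$ need not be trivial, so we introduce auxiliary frames. At $b^0$ write $E_v=\bigoplus_j\mathcal O(k_j)$. Choose an integer $K\ge0$ that bounds all the $k_j$ from above. Choose a finite point $p_v$ inside the core and away from the poles.

Take a frame near $p_v$ adapted to the splitting, and extend it holomorphically in $b$. Allowing a pole of order $K-k_j$ at $p_v$ in the $j$-th coordinate gives a bundle $\widetilde E_v\supset E_v$. The bundle $\widetilde E_v(-Kp_v)$ is trivial at $b^0$. It is therefore trivial for nearby $b$, with a global frame holomorphic in $b$.

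In this frame, a section of $E_v$ is a $\mathbb C^r$-valued function $\phi$ with a pole of order at most $K$ at $p_v$, subject to

$$rK-\deg E_v\quad\text{linear conditions on a finite jet of }\phi\text{ at }p_v.\tag{5}$$

The conditions are holomorphic in $b$. Near a node we have $\phi=G(\zeta)c(\zeta)$, where $c$ gives the normal coordinates. The matrices $G^{\pm1}$ are holomorphic in $b$ and for $|\zeta|<2\rho$.

## 3 Proof of Theorem 1

We reduce the search for global sections of $E(a)$ to a finite linear system.

Multiplying a section by the scalar $x_v^{\tau_v}$ on $v$ and all its descendants replaces $x^\Lambda$ by $x^L$ in (4). We do so at every node, and put $g=x^L$, $h=x^{1-L}$.

**Sections on the cores.** Give Laurent series on $|\zeta|=\rho$ the norm $\sum|c_k|\rho^k$, and let $[\,\cdot\,]_-$ denote the part with negative powers. Consider a function $\phi$ on the core of $C_v$, with boundary values of finite norm and a pole of order at most $K$ at $p_v$. It decomposes uniquely as

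$$\phi=\phi^0+\sum_{\text{nodes of }C_v}\phi^-,\qquad \phi^0=\sum_{k=0}^K\phi^0_k\,(z_v-p_v)^{-k},$$

where each $\phi^-$ is a series in negative powers of the local coordinate at that node.

At a given node, all the other summands are holomorphic in the disc. So $c^-:=[G^{-1}\phi]_-$ satisfies

$$c^-=[G^{-1}\phi^-]_-,\qquad \phi^-=[Gc^-]_-.$$

We can therefore take the $\phi^0$ and the $c^-$ as free parameters. The remaining parts of the series $c$, the jets at $p_v$, and the values at the poles are bounded linear functions of these parameters, holomorphic in $b$.

**Matching on the necks.** Write $c=\sum c_k\zeta^k$ and $c'=\sum c'_k\zeta'^k$. Since $\zeta'=x/\zeta$, the condition $c=gc'$ is equivalent to

$$c_{-k}=x^k\,g\,c'_k,\qquad c'_{-k}=x^{k-1}\,h\,c_k\qquad(k\ge1),\tag{6}$$

$$c_0=g\,c'_0.\tag{7}$$

These equations also force both series to converge on the whole neck. So the global sections of $E(a)$ are exactly the solutions of (5), (6) and (7).

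Now regard $g_v,h_v$ as independent small matrices, and set $x_v={\rm tr}(g_vh_v)/r$. For $|x_v|<\rho^2$, the right side of (6) is a bounded operator applied to the $\phi^0$ and $c^-$. It is holomorphic in $(b,g,h)$, with norm $O(\|g\|+\|h\|)$. For small $g,h$, the Neumann series solves (6) uniquely. It gives the $c^-$ as linear functions of the $\phi^0$, holomorphic in $(b,g,h)$.

**The finite system.** If there are $s$ components, the $\phi^0$ have $rs(K+1)$ coordinates. We impose (5) and (7), and we prescribe the value of the section at $z=\infty$. By (3), the number of equations is

$$\sum_v(rK-\deg E_v)+r(s-1)+r=rs(K+1).$$

So we have a square matrix $\mathcal M(b,g,h)$, holomorphic near $(b^0,0,0)$. Let $\Delta=\det\mathcal M$.

At $g=x^L$, $h=x^{1-L}$, the kernel of $\mathcal M$ is the space of sections of $E(a)$ that vanish at $\infty$. A bundle of degree zero on $\mathbb P^1$ has no such non-zero section if and only if it is trivial. Hence $\Delta$ vanishes exactly on $\Theta$.

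Using the adjugate of $\mathcal M$, we obtain $r$ sections whose values at $\infty$ are $\Delta$ times the given basis. Let $B_i(b,g,h)$ be the matrix of their coordinates at the point $b_i$ of $C_{p(i)}$. It is holomorphic. Outside $\Theta$ these sections form a frame of $E(a)$, so $B_i$ is invertible there.

Let $R_i(b)$ be the residue matrix of the limit system at $b_i$, in the auxiliary frame. Residues transform by conjugation, and scalar factors cancel. Therefore

$$A_i=B_i^{-1}R_iB_i.$$

The theorem holds with

$$Q=\Delta\prod_j\det B_j,\qquad P_i=\Delta\prod_{j\ne i}\det B_j\cdot{\rm adj}(B_i)\,R_i\,B_i.\qquad\Box$$

## 4 Proof of Theorem 2

The entries of $x^L$ and $x^{1-L}$ are linear combinations of $x^{\sigma_j}\ell^k$ and $x^{1-\sigma_j}\ell^k$, with $k<r$. So $Q$ and $P=Q^mf(A)$ become regular series.

A regular series with a non-zero leading part is not the zero function. Indeed, divide it by $x^\kappa$ and by the highest power of $\ell$ in its leading part. What remains, for real $\ell\to-\infty$, is a non-zero trigonometric polynomial plus $o(1)$. We may thus identify regular series with their formal expansions.

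We first show that the Taylor series of $P$ and $Q$ come from finitely many series over Noetherian rings.

**The splitting types are bounded.** Let $\bigoplus\mathcal O(k_j)$, with $k_1\ge\dots\ge k_r$, carry a logarithmic connection with $n'$ poles. If $k_j-k_{j+1}>n'-2$, the sum of the first $j$ summands is invariant, because its second fundamental form vanishes for reasons of degree.

Cut the sequence at all such gaps. Each block inherits a logarithmic connection, whose exponents are among the original ones. The degree of the block is minus the sum of its exponents. For our limit systems the real parts of the exponents are bounded by $T+2$. So each block has bounded degree and bounded gaps, and all the $k_j$ are bounded in terms of $r,n,T$.

We may now fix the splitting types of the two limit bundles, and the number $k$ in (2).

**The coefficients are rational.** Choose the auxiliary frames adapted to the splittings. Then (5) says that the $j$-th coordinate has a pole of order at most $k_j$ at $p_v$. The two connection matrices are rational functions with poles of bounded order. All the data in Section 3 are determined by finitely many numbers:

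- the positions $b$ and $p_v$, and the coefficients of the two connection matrices;
- the entries of $\Lambda$, the number $\tau$, and the coefficients of $f$;
- the values $G(0)$ on the two sides of the node, and the basis at $\infty$.

Indeed, the $k$-th Taylor coefficient of $G$ is found from the previous ones by inverting $k\mp{\rm ad}\,\Lambda$. This is possible because the eigenvalues of $\Lambda$ lie in an open strip of width one.

Take the polynomial ring in these numbers. Invert the differences of positions on each sphere, the determinants of the three frames, and $\det(k-{\rm ad}\,\Lambda)$ for all $k\ge1$. The resulting ring $\mathcal R$ is Noetherian. Put

$$\mathcal O=\mathcal R[[g,h]],\qquad \mathfrak m=(g,h)\subset\mathcal O.$$

Modulo $\mathfrak m^N$, only finitely many indices $k$ in (6) and finitely many terms of the Neumann series contribute. When the $c^-$ are finite sums, each coefficient computed in Section 3 is a finite sum of elements of $\mathcal R$. Hence there are elements of $\mathcal O$ that specialize to the Taylor series of $P$ and $Q$, for every solution with the given splitting types.

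Let $D$ be the continuous $\mathcal R$-linear derivation of $\mathcal O$ given by $Dg=Lg$ and $Dh=h(1-L)$. Specializing to a solution, and setting $g=x^L$, $h=x^{1-L}$, maps $\mathcal O$ homomorphically to formal series $\sum p_\lambda(\ell)x^\lambda$. Under this map $D$ becomes $d/d\ell$, and elements of $\mathfrak m$ get positive order.

**Lemma 2.** *For each $\Phi\in\mathcal O$ there is $N$ such that the leading part of every non-zero specialization of $\Phi$ is annihilated by $\chi(d/d\ell)$. Here $\chi$ is the specialization of the characteristic polynomial of $D$ on $\mathcal O/\mathfrak m^N$.*

*Proof.* Let $J$ be the ideal generated by all $D^k\Phi$, $k\ge0$. By the Artin–Rees lemma, $J\cap\mathfrak m^N\subset\mathfrak mJ$ for some $N$. The $\mathcal R$-module $\mathcal O/\mathfrak m^N$ is free of finite rank, so the Cayley–Hamilton theorem gives

$$\chi(D)\Phi\in J\cap\mathfrak m^N\subset\mathfrak mJ.$$

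Let the specialization of $\Phi$ have order $\kappa$. Differentiation in $\ell$ does not lower the order. So every element of $J$ specializes to order at least $\kappa$, and every element of $\mathfrak mJ$ to order greater than $\kappa$. Thus $\chi(d/d\ell)$ kills the terms of $\Phi$ of order $\kappa$. $\Box$

The roots of $\chi$ are sums of fewer than $N$ of the numbers $\sigma_j$ and $1-\sigma_j$. Its degree depends only on $N$ and $r$. Apply Lemma 2 to $P$ and $Q$ in each of the finitely many cases, and enlarge $N$. This proves Theorem 2. $\Box$

## 5 Special Case: Proof of Theorem 3

By [JM, Appendix C], every solution of PVI has the form

$$y=\frac{x(A_0)_{12}}{x\big[(A_0)_{12}+(A_1)_{12}\big]-(A_1)_{12}}$$

for a $2\times2$ solution of (S) with poles $0,x,1$. The only requirement is $\theta_\infty\ne0$, where $2\alpha=(\theta_\infty-1)^2$, and one of the two roots satisfies it. By Theorem 1, $y$ is a quotient of regular series.

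Let $\mathbb F$ be the field generated by $\ell$ and the functions $e^{i\nu\ell}$, $\nu\in\mathbb R$. Expanding the quotient gives a formal series in increasing real powers of $x$ with coefficients in $\mathbb F$, which satisfies PVI. Let $\kappa$ be its order, so that $y_0\in x^\kappa\mathbb F$. A finite sum $\sum p_\lambda(\ell)x^\lambda$ belongs to $x^\kappa\mathbb F$ only if all its exponents have real part $\kappa$. To see this, clear the denominator and compare the largest and smallest real parts.

Using $y\mapsto x/y$, we may assume $\kappa\le\frac12$. If $y_0=1$, the substitution $y\mapsto(y-x)/(y-1)$ makes $\kappa$ negative. So we may also assume $y_0\ne1$.

Let primes denote $d/d\ell$. Then $x/y$ has positive order, while $y/(y-1)$, $y'/y$ and $y''/y$ have non-negative order. Multiply PVI by $x^2/y$. The terms with $\beta$ and $\delta$ have positive order. Up to terms of positive order, we obtain

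$$\frac{y''}y=\Big(1+\frac{y}{2(y-1)}\Big)\Big(\frac{y'}y\Big)^2+\alpha\,\frac{(y-1)(y-x)}{(x-1)^2}-\gamma\,\frac y{y-1}.\tag{8}$$

*Case $\kappa>0$.* Equation (8) gives $(y_0'/y_0)'=0$. This is type 1.

*Case $\kappa=0$.* The function $U=1/y_0$ satisfies

$$U''=\frac12\Big(\frac1U+\frac1{U-1}\Big)U'^2+\alpha\,\frac{U-1}U-\gamma\,\frac U{U-1}.$$

A constant solution gives type 4. Otherwise there is a constant $\lambda^2$ such that

$$U'^2=\lambda^2U(U-1)+2\alpha(1-U)+2\gamma U.$$

Differentiating gives $U''=\lambda^2U-\frac12\lambda^2-\alpha+\gamma$. If $\lambda=0$ we get type 3. If $\lambda\ne0$ we get type 2, and $\lambda$ is purely imaginary because $U\in\mathbb F$.

*Case $\kappa<0$.* If $\alpha\ne0$, the term with $\alpha$ is the only term of negative order in (8), which is impossible. So $\alpha=0$, and

$$y_0''/y_0=\tfrac32(y_0'/y_0)^2-\gamma,\qquad\text{that is,}\qquad (y_0^{-1/2})''=\tfrac\gamma2\,y_0^{-1/2}.$$

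Thus $1/y_0$ is the square of a combination of $x^{\pm\theta/2}$, with $\theta^2=2\gamma$, or of $1$ and $\ell$ if $\gamma=0$. All its exponents must have real part $-\kappa>0$. This leaves only type 5. $\Box$

## 6 Analytic Continuation and Proof of Theorem 4

**Lemma 3.** *A quotient of regular series that is invariant under $\ell\mapsto\ell+2\pi i$ is a meromorphic function of $x$ at $0$.*

*Proof.* Let $P=\sum p_\lambda(\ell)x^\lambda$ and $Q=\sum q_\lambda(\ell)x^\lambda\ne0$. For every integer $k$ we have $P(\ell)Q(\ell+2\pi ik)=Q(\ell)P(\ell+2\pi ik)$. The coefficient of $x^\nu$ in this identity is the finite sum

$$\sum_\lambda\big[p_{\nu-\lambda}(\ell)\,q_\lambda(\ell+2\pi ik)-q_{\nu-\lambda}(\ell)\,p_\lambda(\ell+2\pi ik)\big]e^{2\pi i\lambda k}=0.$$

This is an exponential polynomial in $k$. So the sum over each class $\lambda\in\lambda_0+\mathbb Z$ vanishes separately, as a polynomial in $k$. Substituting $2\pi ik=\ell_0-\ell$, with $\ell_0$ constant, gives $PQ^\circ=QP^\circ$, where

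$$P^\circ=\sum_{\lambda\in\lambda_0+\mathbb Z}p_\lambda(\ell_0)x^\lambda,\qquad Q^\circ=\sum_{\lambda\in\lambda_0+\mathbb Z}q_\lambda(\ell_0)x^\lambda.$$

Choose $\lambda_0$ and $\ell_0\ll0$ so that $Q^\circ\ne0$. Since $P$ and $Q$ converge absolutely at $\ell_0$, both $P^\circ$ and $Q^\circ$ are $x^{\lambda_0}$ times convergent Laurent series. Hence $P/Q=P^\circ/Q^\circ$ is meromorphic. $\Box$

Applied to a root of $x$, Lemma 3 proves the first statement of Theorem 4.

For the second, let $f$ be an elementary symmetric function of the branches of an entry of $A_j$. It is single-valued and meromorphic on $Z$. Choose a polydisc on which all branches are holomorphic. Let one variable $a_i$ range over $\mathbb P^1$, with the others fixed in this polydisc.

Near $a_i=a_k$, Theorem 1 shows that each branch is a quotient of regular series in $x=a_i-a_k$. Near $a_i=\infty$, put $x=1/a_i$. From (S) we have

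$$A_j(xa)=x^{-A_\infty}A_j(a)\,x^{A_\infty},$$

and $xa$ is a simple collision. So the same conclusion holds there.

By Lemma 3, $f$ is rational in $a_i$. A holomorphic function on a polydisc that is rational in each variable separately is rational, by a classical theorem of Hurwitz. Thus $f$ is rational, and the solution is algebraic. $\Box$

## 7 Frobenius Manifolds: Proof of Theorem 5

We recall the following facts from [D2]. Let $V$ be the space of flat vector fields, with metric $\eta$ and unit $\mathbf 1$. The grading operator $\mu$ is skew-symmetric, with $\mu\mathbf 1=\mu_1\mathbf 1$ and $d_\alpha=1+\mu_1-\mu_\alpha$. The degrees lie in $(0,1]$ exactly when $\mu_1$ is the least eigenvalue and all $|\mu_\alpha|<\frac12$.

Multiplication by the Euler field is $\mathcal U=\sum u_i\Pi_i$. Here the $u_i$ are the canonical coordinates and the $\Pi_i$ are symmetric projectors of rank one. Regard the Hessian $H$ of the potential as an operator on $V$. Then

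$$dH=\sum\Pi_i\,du_i,\qquad d\mathcal U=dH+[dH,\mu].\tag{9}$$

For any constant $\nu$, the matrices $-\Pi_i(\mu+\nu)$ solve (S) with $a=u$. We take

$$A_i=-\Pi_i\big(\mu+\tfrac12\big),\qquad A_\infty=\mu+\tfrac12.\tag{10}$$

### 7.1 From Manifolds to Groups

For (10), the system (1) reads $(\mathcal U-z)Y'=(\mu+\frac12)Y$. Differentiating shows that $\eta((\mathcal U-z)Y_1,Y_2)$ is constant on pairs of solutions. So the monodromy preserves a non-degenerate symmetric form $(\ ,\ )$.

Each $A_i$ has rank one and trace $-\frac12$. Its monodromy is therefore a reflection $s_i$, in a vector $e_i$ with $(e_i,e_i)=2$. The product $w=s_1\cdots s_n$ is diagonalizable, with eigenvalues $-e^{2\pi i\mu_\alpha}\ne1$. The image of $w-1$ lies in the span of the $e_i$, so the $e_i$ form a basis.

Suppose that the manifold is algebraic. Then the $t^\alpha$ and the $\Pi_i$ are algebraic functions of $u$. The $t^\alpha$ are homogeneous of degree $d_\alpha$, so the $d_\alpha$ are rational. Since the least degree is $1+2\mu_1$, the $\mu_\alpha$ are rational too, and $w$ has finite order.

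The $A_i$ have finitely many branches. So the tuple $(s_1,\dots,s_n)$ has a finite orbit, up to conjugation, under the braid group. This group acts by the Hurwitz moves $(s,s')\mapsto(s',s'ss')$ on adjacent pairs. Since ${\rm tr}(s_is_j)=n-4+(e_i,e_j)^2$, the products $(e_i,e_j)$ take finitely many values on the orbit.

**Lemma 4.** *The group $W$ generated by the $s_i$ is a finite real reflection group.*

*Proof.* Let $I=\{i_1<\dots<i_k\}$. Let $V_I$ be the span of the $e_i$ with $i\in I$, and put $c=s_{i_1}\cdots s_{i_k}$. Hurwitz moves bring the tuple to the form $(s_{i_1},\dots,s_{i_k},s'_{k+1},\dots,s'_n)$, with the same product $w$.

Powers of the full twist on the first $k$ strands conjugate the first $k$ reflections by powers of $c$, and fix the others. So for $v\in V_I$ and $j>k$, the numbers $(c^mv,e'_j)$, $m\in\mathbb Z$, take finitely many values.

Suppose that $cv=\zeta v$ with $0\ne v\in V_I$ and $\zeta$ not a root of unity. Then $(v,e_j')=0$ for all $j>k$. Hence $wv=\zeta v$, which contradicts the finite order of $w$. So all eigenvalues of $c$ on $V_I$ are roots of unity.

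Let $\Gamma$ be the Gram matrix of the $e_i$. Write its principal submatrix as $\Gamma_I=S+S^T$, with $S$ upper triangular and ones on the diagonal. Coxeter's identity gives $c|_{V_I}=-S^{-1}S^T$. This matrix is conjugate to the transpose of its inverse, so its spectrum is invariant under $\zeta\mapsto\zeta^{-1}$. Therefore

$$\det\Gamma_I=\det\big(1-c|_{V_I}\big)=\prod_\zeta(1-\zeta)$$

is a product of factors $|1-\zeta|^2$, $2$ and $0$. It is non-negative, and so are all its Galois conjugates.

For $|I|=2$ we get $\Gamma_{ij}^2=2+\zeta+\zeta^{-1}$. So the entries of $\Gamma$ are totally real algebraic integers. Every Galois conjugate of $\Gamma$ is non-degenerate and has non-negative principal minors, so it is positive definite. In the basis $e_i$, the elements of $W$ thus have entries that are integers of a fixed number field, bounded in every embedding. There are finitely many such matrices. $\Box$

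We have obtained a pair $(W,w)$ with $w$ quasi-Coxeter.

### 7.2 From Groups to Manifolds

Let $w=s_1\cdots s_n$ be quasi-Coxeter in $W$, acting on $V=\mathbb C^n$ with invariant symmetric form $\eta$. The roots of the $s_i$ form a basis, so $w$ has no eigenvalue $1$.

For $u\in Z$, take the local system with monodromies $s_i$. Extend it to a bundle $E$ with semisimple residue matrices, having eigenvalues $-\frac12,0,\dots,0$ at each $u_i$ and eigenvalues $\mu_\alpha+\frac12\in(0,1)$ at $\infty$. The spectrum of $w$ is invariant under inversion, so $\sum\mu_\alpha=0$ and $\deg E=0$.

**Lemma 5.** *The bundle $E$ is trivial.*

*Proof.* It suffices to show that a section of $E^*$ vanishing at $\infty$ is zero. Pairing it with the horizontal sections gives a multivalued holomorphic function $\xi(z)$, with values in $V^*\cong V$ and monodromies $s_i$. It is $O(|z-u_i|^{-1/2})$ at $u_i$ and $O(|z|^{-1-\epsilon})$ at $\infty$.

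So each branch of the primitive $\int\xi\,dz$ has finite limits at these points. Its monodromy around $u_i$ is an affine map with linear part $s_i$ and a fixed point. This map therefore fixes a hyperplane parallel to the mirror of $s_i$.

The roots are independent, so these $n$ hyperplanes have a common point. After subtracting that point, the primitive has monodromy in $W$. Its squared $W$-invariant Hermitian norm is then a bounded subharmonic function on the punctured sphere, hence constant. So the primitive is constant and $\xi=0$. $\Box$

We obtain a solution $A_i(u)$ of (S) with $A_\infty=\mu+\frac12$. Normalize the fundamental solution by $Y=(1+O(1/z))\,z^{-A_\infty}$, so that its monodromy matrices are the $s_i$. The exponents are non-resonant, so these matrices determine the $A_i$. Continuation in $u$ acts on them by Hurwitz moves, within the finite set $W^n$. Thus the solution has finitely many branches, and by Theorem 4 it is algebraic.

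Define $\Pi_i$ by (10). These are $n$ operators of rank one with sum $1$, so they are complementary projectors. Put $\mathcal U=\sum u_i\Pi_i$.

**Symmetry.** The symmetric matrix $\mathcal G(z)=Y^{-T}\eta\,Y^{-1}$ is single-valued. The root of $s_i$ is orthogonal to its mirror. Hence $\mathcal G$ is holomorphic at $u_i$, and $\mathcal G(u_i)$ annihilates the image of $A_i$, which is the image of $\Pi_i$.

Invariance under $w$ shows that $\eta$ pairs two eigenspaces of $\mu$ only if $\mu_\alpha+\mu_\beta\in\mathbb Z$, that is, $\mu_\alpha+\mu_\beta=0$. So $\mu$ is skew-symmetric, and $\mathcal G=z\eta+O(1)$ at $\infty$. It follows that $\mathcal G=\eta\,(z-\mathcal U)$. Hence $\mathcal U$ and the $\Pi_i$ are symmetric.

**The potential.** For $i\ne j$, the equations (S) become

$$\frac{\partial\Pi_i}{\partial u_j}=\frac{\Pi_j\mu\Pi_i-\Pi_i\mu\Pi_j}{u_i-u_j}.\tag{11}$$

Together with $\sum\Pi_i=1$, this gives $\partial\mathcal U/\partial u_j=\Pi_j+[\Pi_j,\mu]$. Since $|\mu_\alpha-\mu_\beta|<1$, the equation $H+[H,\mu]=\mathcal U$ has a unique solution $H$. It is symmetric and algebraic, and it satisfies (9).

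Now assume that $W$ is irreducible. Choose an eigenvector $\mathbf 1$ of $\mu$ for the least eigenvalue $\mu_1$. We claim that no $\Pi_i\mathbf 1$ vanishes identically.

Let $I$ be the set of $i$ with $\Pi_i\mathbf 1\equiv0$. It is a proper subset, since $\sum\Pi_i\mathbf 1=\mathbf 1$. For $i\in I$ and $j\notin I$, equation (11) gives $\Pi_i\mu\Pi_j\mathbf 1=0$. As $\Pi_j$ has rank one, $\Pi_i\mu\Pi_j=0$, and by transposition $\Pi_j\mu\Pi_i=0$. So $\sum_{i\in I}\Pi_i$ commutes with all the $A_j$. By irreducibility, $I$ is empty.

Put $t=H\mathbf 1\in V$. Then $dt=\sum\Pi_i\mathbf 1\,du_i$, so the components $t^\alpha$ in an eigenbasis of $\mu$ are local coordinates at generic $u$. The operators $C_\xi=\partial_\xi H$, for $\xi\in V$, are symmetric, commute, and satisfy $C_\xi\mathbf 1=\xi$. They define a semisimple Frobenius algebra with unit $\mathbf 1$, and the tensor $\eta(C_\xi\,\cdot\,,\cdot\,)$ is totally symmetric.

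Let $\mathcal E=\sum u_i\,\partial/\partial u_i$. From $\mathcal EH=\mathcal U=H+[H,\mu]$ we obtain

$$\mathcal Et^\alpha=d_\alpha t^\alpha,\qquad \mathcal EH_{\alpha\beta}=(d_F-d_\alpha-d_\beta)H_{\alpha\beta},\qquad d_F=3+2\mu_1>2,$$

where $H_{\alpha\beta}=\eta(H\partial_\alpha,\partial_\beta)$. Hence $H_{\alpha\beta}$ is the Hessian of

$$F=\sum_{\alpha,\beta}\frac{d_\alpha d_\beta\,t^\alpha t^\beta H_{\alpha\beta}}{d_F\,(d_F-d_\beta)}.$$

This is an algebraic, quasi-homogeneous solution of the WDVV equations with the required degrees.

### 7.3 The Correspondence

For a manifold as in 7.1, the system (10) is determined by its monodromy, because its exponents are non-resonant. So it is the system constructed in 7.2.

If $W$ is reducible, the roots split into two orthogonal sets, and this system is the direct sum of the systems of the two factors. Then $H$ is block diagonal, and the manifold is a product. Conversely, a product has reducible monodromy. So irreducible manifolds correspond to irreducible groups.

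For irreducible $W$, the tuple $(s_i)$ determines the $\Pi_i$ and $\mu$ up to a constant conjugation, and $\eta$ up to a scalar. The only further choice is the vector $\mathbf 1$. Changing it is one of the Legendre transformations allowed in 1.1.5.

Finally, the braid group acts transitively on the factorizations of a quasi-Coxeter element into $n$ reflections [BGRW, Theorem 1.1]. So all tuples with the same $(W,w)$ give branches of one manifold. Conversely, Hurwitz moves change neither $W$ nor $w$, so the pair is an invariant of the manifold. The constructions of 7.1 and 7.2 are therefore mutually inverse. $\Box$
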